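\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Confined random polygons are hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The closed polygon through $n$ independent uniform points of a cube or a ball is a standard model of a confined ring polymer. Small knotted summands, which make long unconfined polygons composite, have been believed to be rare in this model. We prove that, for every convex container, the polygon is a hyperbolic knot with probability $1-O(n^{-c})$, where $c>0$ is an absolute constant. In particular, with high probability it is nontrivial, prime and not a satellite. The proof compares a hypothetical essential torus with a rotating plane.
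\end{abstract}

\maketitle

\section{Introduction}

A ring polymer packed into a small container, such as DNA in a viral capsid, can be modelled by a random closed polygon in a convex region. In the early 1960s, Frisch and Wasserman \cite{FW} and Delbr\"uck \cite{Del} conjectured that long random polygons are knotted with high probability. Without confinement, this was proved for lattice polygons by Sumners and Whittington \cite{SW} and Pippenger \cite{Pip}, and for Gaussian polygons by Diao, Pippenger and Sumners \cite{DPS}. These proofs find many small knotted summands, so the typical knot in those models is composite.

In 2000, Millett \cite{Mil} considered the \emph{uniform random polygon}, also called the random jump model, which joins $n$ independent uniform points of a cube or a ball in cyclic order. It has become a standard model of confinement; see \cite{Ars} and the survey \cite{EZ}. Its edges are about as long as the container is wide. Even-Zohar, Hass, Linial and Nowik \cite{EHLN} noted that confinement seems to suppress local knotting in this model, and recorded the Frisch--Wasserman--Delbr\"uck conjecture as open for it.

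By Thurston \cite{Thu}, every knot is trivial, a torus knot, a satellite, or hyperbolic, and composite knots are satellites. Which class is typical under confinement? To our knowledge, it was not known even whether the uniform random polygon is prime with high probability. We answer the question for every convex container.

\begin{named}{Theorem~\ref{Thm:Main}}
Let $\mu$ be a probability measure on a convex body $C\subset\R^3$ whose density lies between two positive constants. Let $K_n$ be the closed polygon through $n$ independent points with law $\mu$. With probability $1-O(n^{-\eps})$, where $\eps=10^{-4}$, both of the following hold:
\begin{enumerate}
\item The complement of $K_n$ admits a complete hyperbolic structure of finite volume. In particular, $K_n$ is nontrivial, prime and not a satellite.
\item The exterior of $K_n$ contains an essential planar surface whose boundary consists of at least $n/(2\log^2n)$ meridians.
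\end{enumerate}
\end{named}

Hyperbolicity was known to be typical in models built from a long random walk on a fixed braid or mapping class group, by work of Ma \cite{Ma} and of Ichihara and Ma \cite{IM}. There the number of strands is fixed, and one can use the dynamics of a fixed surface. Here a typical plane meets a number of strands proportional to $n$. For polygons with independent Gaussian vertices, Kolpakov and Rivin \cite{KR} recently studied the crossings of a projection and the knot types that occur for small $n$.

Our proof runs as follows. A plane through the middle of $C$ cuts $K_n$ into two tangles. Arcs that barely cross the plane may be split from the rest. We show that no disc or annulus separates the other arcs, apart from a tube around one of them. If $K_n$ is a satellite, its complement contains a knot exterior $W$. A plane that turns through half a revolution must at some moment cut $W$ in a surface with noncyclic image in $\pi_1(W)$. At that moment we find a meridian disc of the solid torus $S^3\setminus W$ that meets $K_n$ only in edges lying almost in the plane. For a well chosen path of planes, one such edge can be completed to an unknot with winding number one in a knotted solid torus, which is impossible.

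Analysing a companion torus through its intersections with level spheres goes back to Schubert \cite{Sch}; see also Schultens \cite{Schu}. The fact that straight strands cannot follow a knotted tube was used by Hui \cite{Hui} to exclude essential tori from complements of closed geodesics in the $3$-torus. Our last step applies it to a strand with two corners.

\section{Preliminaries}\label{Sec:Prelim}

Let $C$, $\mu$ and $\eps$ be as above, and write $K=K_n$. Almost surely $K$ is embedded, and we view it as a knot in $S^3=\R^3\cup\{\infty\}$. After a similarity, $C$ contains the ball of radius $10$ about the origin. We take $n$ large, and say that an event holds \emph{with high probability} if it fails with probability $O(n^{-\eps})$. The letter $c$ denotes small positive constants. All constants may depend on $C$ and $\mu$.

\begin{definition}
An oriented plane $\Pi=\{x:\langle x,\nu\rangle=t\}$, with $|\nu|=1$, is \emph{central} if $|t|\le1$. Its \emph{upper} side is the side to which $\nu$ points. Suppose $\Pi$ contains no vertex of $K$.
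\begin{enumerate}
\item The points of $K\cap\Pi$ are \emph{punctures}. They cut $K$ into upper and lower \emph{arcs}.
\item An arc is \emph{heavy} if it contains a segment of an edge $e$, of length $\ell$ and at distance at least $d$ from $\Pi\cup\partial C$, where $d\le 1$ and
\[\ell^2d\ge n^{-1/2+3\eps}|e|.\]
Otherwise it is \emph{light}.
\item A puncture is \emph{firm} if both arcs at it are heavy, and \emph{loose} if both are light.
\end{enumerate}
\end{definition}

\begin{definition}
For an edge $e$, put $h_0(e)=n^{-1/2+4\eps}/|e|$. Call $e$ \emph{marginal} if its midpoint is within $h_0(e)$ of $\partial C$. Put $h(e)=n^{-1/10}$ if $e$ is marginal, and $h(e)=h_0(e)$ otherwise. The edge $e$ is \emph{flat} for $\Pi$ if both its endpoints are within $h(e)$ of $\Pi$.
\end{definition}

The distance to $\partial C$ is concave on $C$, so both endpoints of a marginal edge are within $2h_0(e)$ of $\partial C$. The part of a convex surface inside a convex set $\Omega$ has area at most that of $\partial\Omega$. By the coarea formula,
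\begin{equation}\label{Eq:Shell}
\mu\{x\in\Omega:\dist(x,\Pi\cup\partial C)\le s\}=O(s\cdot\operatorname{area}\partial\Omega).
\end{equation}
Apply this to $C$ for one endpoint of $e$, and to balls of dyadic radii about that endpoint for the other. For a fixed plane $\Pi$ and a constant $A$, we get
\begin{equation}\label{Eq:Flat}
\Pr\bigl(|e|\ge n^{-1/3-\eps},\ \partial e\text{ within }Ah_0(e)\text{ of }\Pi\cup\partial C\bigr)=O(n^{-1+8\eps}\log n).
\end{equation}
This covers both flat and marginal edges.

\begin{lemma}\label{Lem:Typical}
With high probability, the following hold.
\begin{enumerate}
\item Every edge has length at least $n^{-1/3-\eps}$. Hence $cn^{-1/2+4\eps}\le h(e)\le n^{-1/10}$.
\item No edge has both endpoints within $n^{-1/2-\eps}$ of the line through another edge.
\item If $u,v,x$ are consecutive vertices, in either order along $K$, and $uv$ is marginal, then $\dist(x,\partial C)\ge n^{-1/100}$.
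\item Given two balls of radius $1/10$ inside the ball of radius $10$ about the origin, any $\log^2n$ consecutive edges include one that joins them.
\item Every central plane has at most $n^{9\eps}$ flat edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) fails with probability $O(n^{-3\eps})$. A given pair of edges violates (2) with probability $O(n^{-1-2\eps})$ if they are adjacent, and $O(n^{-2-4\eps})$ otherwise. Statement (3) follows from \eqref{Eq:Shell} and \eqref{Eq:Flat}. For (4), it suffices to consider finitely many balls of radius $1/20$, and edges without common vertices are independent. For (5), split the edges into three classes of independent edges, and apply \eqref{Eq:Flat} and Chernoff's bound to each plane in an $n^{-1}$-net.
\end{proof}

We assume these properties from now on. By (4), applied to balls about $\pm5\nu$, every central plane has a firm puncture on any $\log^2n$ consecutive edges.

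\begin{lemma}\label{Lem:Heavy}
Let $v$ be the endpoint of an edge $e$ that is farther from $\Pi$. If $\dist(v,\Pi)>h(e)$, then the arc containing $v$ is heavy. In particular, every loose puncture lies on a flat edge.
\end{lemma}

\begin{proof}
If $e$ is not marginal, take the segment from $5/8$ to $3/4$ of the way along $e$ towards $v$. It lies on the same side as $v$, at distance at least $h_0(e)/4$ from $\Pi\cup\partial C$, and so it makes the arc heavy.

If $e$ is marginal, let $e'$ be the other edge at $v$. By Lemma~\ref{Lem:Typical}(3), $|e'|\ge n^{-1/100}/2$. Take the segment of $e'$ between the fractions $cn^{-1/10}$ and $2cn^{-1/10}$ of the way from $v$. By concavity it is at distance at least $cn^{-11/100}$ from $\Pi\cup\partial C$, so $\ell^2d/|e'|\ge cn^{-32/100}$.
\end{proof}

Next, let $W\subset\operatorname{int}C$ be a smoothly embedded exterior of a nontrivial prime knot, and let $T=\partial W$. The closure $V$ of $S^3\setminus W$ is a solid torus. A sphere transverse to $T$ meets it in inessential curves and meridians of $V$. Indeed, once the inessential curves are removed by compressing the sphere, an innermost disc lies in $V$, because $T$ is incompressible in $W$. Since the knot is prime, every annulus in $W$ bounded by two meridians is boundary parallel. A connected subset of $W$ is \emph{cyclic} if its fundamental group has cyclic image in $\pi_1(W)$, and it \emph{carries} $W$ if the image is all of $\pi_1(W)$.

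\begin{lemma}\label{Lem:Rotate}
Let $\mathcal U$ be a connected open set of oriented planes that contains some plane with both orientations. Then $\mathcal U$ contains a plane $\Pi$ transverse to $T$ such that some component of $W\cap\Pi$ is not cyclic.
\end{lemma}

\begin{proof}
Suppose not. Let $F$ be the intersection of $W$ with one plane of $\mathcal U$, or with two parallel ones, transverse to $T$. We claim that exactly one component of $W\setminus F$ carries $W$.

Compress $F$ in $W$ as far as possible. The resulting components are incompressible, planar and cyclic, so they are spheres, discs or meridional annuli. Each cuts off a ball or a region of parallelism, so some complementary component carries $W$. Loops in it can be pushed off the $2$-handles added by the compressions. Thus a component of $W\setminus F$ carries $W$. If two did, then $\pi_1(W)$ would fix two vertices of the tree dual to the lifts of $F$. It would then fix an edge, although $F$ has cyclic components. This proves the claim.

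Give a transverse plane the sign $+$ or $-$ according as the carrying component is above or below it. Let $\Pi\in\mathcal U$ be arbitrary. Choose $\nu$ near its normal so that $\langle\cdot,\nu\rangle$ is Morse on $T$ with distinct critical values. Choose transverse planes $\Pi_1,\Pi_2$ near $\Pi$, with normal $\nu$, so that $\Pi\cap C$ lies strictly between them.

If two such planes are separated by at most one critical value, then the part of $W$ between them deformation retracts to its intersection with one of them. Its components are therefore cyclic, and by the claim the two planes have the same sign. Hence $\Pi_1$ and $\Pi_2$ have the same sign, and all transverse planes near $\Pi$ share it. So the sign extends to a locally constant function on $\mathcal U$. But it changes when the orientation is reversed.
\end{proof}

\section{Two properties of the random polygon}\label{Sec:Random}

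This section contains the remaining probabilistic input.

\subsection{A path of clean planes}

\begin{definition}
A plane $\Pi$ is \emph{clean} if every edge $e$ that is flat for $\Pi$ satisfies both of the following.
\begin{enumerate}
\item[(C1)] If $v$ is an endpoint of $e$ and $vx$ is the other edge at $v$, then $\dist(x,\Pi)>n^\eps(h(e)+h(vx))$.
\item[(C2)] If $f\ne e$ is within $n^{1/100}$ steps of $e$ along $K$ and is not adjacent to $e$, then some endpoint of $f$ is farther than $h(f)+4h(e)$ from $\Pi$.
\end{enumerate}
\end{definition}

The clean planes form an open set.

\begin{proposition}\label{Prop:Path}
With high probability, there is a path of clean planes with $|t|<1/2$ that joins some plane to the same plane with the opposite orientation.
\end{proposition}

\begin{proof}
Let $\Pi(\theta,t)$ have normal $(\cos\theta,\sin\theta,0)$ and offset $t$. In the counts below we include only edges of length at least $n^{-1/3-\eps}$.

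Fix a segment of length $\Lambda\ge n^{-1/10}$ in the $(\theta,t)$-plane. For each dyadic $\eta$ in the range of $h$, choose $O(\Lambda/\eta)$ sample planes, so that inside $C$ every plane of the segment is within $\eta$ of a sample plane. Suppose a plane of the segment violates (C1) at consecutive vertices $u,v,x$, where $e=uv$ and $\eta\le h(e)<2\eta$. Let $\Pi'$ be the nearby sample plane. Then $e$ is as in \eqref{Eq:Flat} for $\Pi'$, and $x$ is within $O(n^\eps)\max\{\eta,h_0(vx)\}$ of $\Pi'\cup\partial C$. Given $u$ and $v$, the latter event has probability $O(n^\eps\eta)$, by \eqref{Eq:Shell} applied to dyadic balls about $v$. Summing over triples, sample planes and $\eta$ shows that the expected number of triples violating (C1) on the segment is
\begin{equation}\label{Eq:Triples}
O(\Lambda n^{10\eps}).
\end{equation}

Put $r=n^{-1/100}$. The bound \eqref{Eq:Triples} gains a factor $r$ if we also require either of the following:
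\begin{enumerate}
\item[(a)] $x$ is within $r$ of the line through $v$ parallel to the third axis;
\item[(b)] the vertex before $u$ or the vertex after $x$ is within $r$ of the plane.
\end{enumerate}
For (a), intersect the balls with a cylinder before applying \eqref{Eq:Shell}. For (b), use independence.

Similarly, given $e$, a particular edge $f$ violates (C2) near $\Pi'$ with probability $O(n^{-1+8\eps}\log n+\eta^2)$. So the expected number of pairs violating (C2) on the segment is $O(\Lambda n^{-8/100})$.

Now let $N=\lceil n^{2/100}\rceil$ and $t_0=n^{-3/100}$. Consider the ladder with rails $t=0$ and $t=t_0$, for $0\le\theta\le\pi$, and with rungs $\theta=j\pi/N$, for $0\le t\le t_0$. By the estimates above, with high probability:
\begin{itemize}
\item (C2) holds on the whole ladder, and (C1) holds on every rung;
\item no violation of (C1) on the rail $t=0$ satisfies (a) or (b);
\item no two disjoint triples violate (C1), one on each rail, between the same two consecutive rungs.
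\end{itemize}
For the last item, independence bounds the expected number of such pairs by $O(N(n^{10\eps}/N)^2)$.

Suppose that, between two consecutive rungs, $(u,v,x)$ violates (C1) at $\Pi(\theta,0)$ and some triple violates it at $\Pi(\theta',t_0)$. The triples overlap, and each lies within $s=2n^{-1/10+\eps}$ of its plane. The two planes are $o(r)$ apart in $C$, and (b) fails, so the triples have the same vertices. Thus $v$ and $x$ are within $s$ of both planes. As (a) fails, $|\theta-\theta'|=O(s/r)$, and then $t_0=O(s/r)$. This is false.

So between any two consecutive rungs one rail is clean, and the ladder contains a clean path from $\Pi(0,0)$ to $\Pi(\pi,0)$.
\end{proof}

\subsection{Anchors}

Two arcs in a half-space have no linking number, because their ends can move. We obtain a substitute when one of the arcs is suitably knotted.

Fix hyperbolic knots $k_1,k_2$ with non-homeomorphic exteriors. Each knot group contains three meridians that freely generate a free group. To see this, let $m$ be a meridian and let $g$ be a high power of a loxodromic element whose fixed points lie inside a fundamental domain for $\langle m\rangle$. By ping-pong, $m$ and $g$ generate a free group of rank two. Take $m$, $gmg^{-1}$ and $g^2mg^{-2}$.

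\begin{definition}\label{Def:Anchor}
Let $H$ be the closed upper half-space of $\Pi$, together with $\infty$. An \emph{anchor of type $j$} is an upper arc $\beta$ with firm endpoints, together with a ball $B_\beta$ and two triangles in the interior of $H$, such that:
\begin{enumerate}
\item each triangle has two sides on $\beta$ and its third side in $B_\beta$;
\item closing $\beta$ by an arc in $\Pi$ gives the knot $k_j$;
\item $H\setminus(\beta\cup B_\beta)$ is $\pi_1$-injective in $H\setminus\beta$;
\item $\beta$ contains a unit segment of an edge, at distance at least $1$ from $\Pi\cup\partial C$ and at least $\log^{-3}n$ from the other edges of $\beta$.
\end{enumerate}
If $\Gamma$ is an integer combination of oriented upper arcs that miss $\beta\cup B_\beta$, then $\Gamma\cdot\beta$ denotes its algebraic intersection number with the two triangles.
\end{definition}

\begin{proposition}\label{Prop:Anchor}
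With high probability, the following holds for every central plane $\Pi$ containing no vertex, every $j\in\{1,2\}$, and every set $Y$ of at most $\log^3n$ edges. Let $\Gamma$ be a combination of upper arcs with coefficients in $\{0,\pm1,\pm2\}$, in which some heavy arc $\alpha$ has nonzero coefficient. Optionally, let $\beta_0\neq\alpha$ be an anchor. Suppose the edges of $\Gamma$ and $\beta_0$ belong to $Y$. Then there is an anchor $\beta$ of type $j$, with $\beta\cup B_\beta$ disjoint from $Y$, such that
\[\Gamma\cdot\beta\ne0\quad\text{and}\quad\beta_0\cdot\beta\ne0.\]
\end{proposition}

\begin{proof}
Write $\lambda=\log n$ and $\rho=\lambda^{-2}$. The numbers $\Gamma\cdot\beta$ and $\beta_0\cdot\beta$ are weighted counts of the intersections of edges of $Y$ with the triangles. Fix $Y$, these weights, and a plane in an $n^{-1}$-net. There are $\exp(O(\lambda^4))$ choices. Condition on the endpoints of the edges in $Y$. Suppose that these edges satisfy Lemma~\ref{Lem:Typical}(2), and that the weights come from a plane $\Pi$ near the chosen one.

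We show that, for a constant $m$, any block of $m$ consecutive vertices avoiding those endpoints forms the required anchor with probability at least $n^{-1+\eps}$. Its vertices will be much farther than $n^{-1}$ from $\Pi$, so it also serves for the nearby planes. There are at least $n/(2m)$ disjoint blocks, so a union bound then finishes the proof.

\textbf{Step 1: Two targets.} For $i=1,2$ we choose a set $Y_i$ of edges, an edge $e_i\in Y_i$, and a segment $\sigma_i\subset e_i$ above $\Pi$. The segment has length $\ell_i\le\rho$. It is at distance at least $d_i$ from $\Pi\cup\partial C$, and at least $\delta_i\le d_i$ from the other edges in $Y_i$.

Let $\sigma\subset e_1$ be a segment that makes $\alpha$ heavy, with parameters $\ell$ and $d$. Put
\[Y_1=Y,\qquad d_1=d,\qquad \delta_1=n^{-1/2-\eps}\lambda^{-5}\ell/|e_1|.\]
By Lemma~\ref{Lem:Typical}(2), the points of $e_1$ within $\delta_1$ of the line through another edge form an interval of length at most $4\ell\lambda^{-5}$. So we can take $\sigma_1\subset\sigma$ with $\ell_1=\min\{\rho,\ell\lambda^{-4}\}$. Then $\ell_1d_1\delta_1\ge\lambda^{-O(1)}n^{-1+2\eps}$.

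Let $Y_2$ be the set of edges of $\beta_0$. Take $\sigma_2$ inside the segment of Definition~\ref{Def:Anchor}(4), at distance at least $1/4$ from $\sigma_1$, with $\ell_2=\rho$, $d_2=1$ and $\delta_2=\lambda^{-3}$. If there is no $\beta_0$, use an arbitrary such segment and ignore the corresponding requirement.

\textbf{Step 2: The shape of the anchor.} Let $y_0=-5\nu$, and pick $y_i\in\sigma_i$. Choose a point $q$ within $1$ of $5\nu$ such that $q$ is farther than $\rho$ from $Y$, is at least $c$ from the lines through $e_1$ and $e_2$, and sees $y_0,y_1,y_2$ in directions $u_0,u_1,u_2$ at mutual angles at least $c$. The excluded points have small volume, so $q$ exists. Let $B_\beta$ be the ball of radius $\rho$ about $q$.

Represent the three free meridians of $k_j$ by disjoint paths from $\infty$ to the knot, and straighten the paths to rays in the directions $u_i$. We get a small polygon of type $k_j$ in $B_\beta$ with three distinguished edges. The half-strips swept out by these edges in the directions $u_i$ are disjoint from each other and from the rest of the polygon.

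Replace the distinguished edge for $u_0$ by two parallel edges that end near $y_0$. For $i=1,2$, replace the distinguished edge for $u_i$ by two edges meeting at a \emph{tip} $x_i\in C$ above $\Pi$. We require that $|x_i-q|\ge c$ and that $x_i-q$ have direction within $O(\rho)$ of $u_i$.

The part of this path above $\Pi$ is an anchor. Indeed, outside $B_\beta$ it is a trivial tangle whose group is free on the three chosen meridians, which gives (3). The edges towards $y_0$ give (4) and the firm endpoints. All this persists when each vertex other than the tips moves by at most $c\rho$. By compactness of the set of triples $(u_0,u_1,u_2)$, the number $m$ of vertices and the constant $c$ can be chosen uniformly.

\textbf{Step 3: The tips.} Fix $i$, let $b,b'$ be the neighbours of $x_i$, and put $\kappa=\lambda^{-6}$. For $y\in\sigma_i$ and $s\in[d_i/4,d_i/2]$, let $p$ be the point at distance $s$ beyond $y$ on the ray from $b$ through $y$. Call $(b,b',y,s)$ \emph{good} if both of the following hold:
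\begin{itemize}
\item seen from $y$, all points of the edges in $Y_i\setminus\{e_i\}$ make an angle at least $\kappa$ with the line $by$;
\item seen from $p$, all points of the edges in $Y_i$ make an angle at least $\kappa$ with the line $b'p$.
\end{itemize}
Each edge excludes only a slab of thickness $O(\kappa)$ for $b$, and then for $b'$. So all but a fraction $O(\lambda^3\kappa/\rho)=o(1)$ of the quadruples are good.

For a good quadruple, the line $by$ is at least $c\delta_i\kappa$ from the edges other than $e_i$. The point $p$ is at least $cd_i\kappa$ from all edges in $Y_i$, so the line $b'p$ is at least $cd_i\kappa^2$ from them. Let $w$ be a unit normal to the plane through $b$ and $e_i$, and let $0<\xi<c\delta_i\kappa^2$. As the tip moves from $p-\xi w$ to $p+\xi w$, the two edges at the tip cross $Y_i$ exactly once, at $y$.

So switching between these two positions of $x_2$ changes $\beta_0\cdot\beta$. Switching $x_1$ changes $\Gamma\cdot\beta$ and preserves $\beta_0\cdot\beta$. For at least one of the four pairs of positions, both numbers are nonzero. For fixed $b$, the map $(y,s,\pm\xi)\mapsto p\pm\xi w$ is injective with Jacobian at least $c$. Hence the block succeeds with probability at least
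\[\lambda^{-O(1)}(\ell_1d_1\delta_1)(\ell_2d_2\delta_2)\ge n^{-1+\eps}.\qedhere\]
\end{proof}

\section{Companion tori}\label{Sec:Tori}

We now assume the conclusions of Lemma~\ref{Lem:Typical} and Propositions~\ref{Prop:Path} and~\ref{Prop:Anchor}. The rest of the argument is deterministic.

A \emph{companion exterior} is a smooth exterior $W\subset\operatorname{int}C\setminus K$ of a nontrivial prime knot, such that $T=\partial W$ is incompressible in $S^3\setminus K$. We allow $T$ to be boundary parallel. Every meridian disc of the complementary solid torus $V$ meets $K$. A central plane is \emph{regular} if it is transverse to $T$ and contains no vertex of $K$. We say that $W$ \emph{dominates} a regular plane $\Pi$ if some component of $W\cap\Pi$ has firm punctures in at least three of its complementary discs in $\Pi\cup\{\infty\}$.

\begin{theorem}\label{Thm:Dominate}
Every companion exterior dominates every regular plane.
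\end{theorem}

The proof occupies this section.

\subsection{Discs and annuli on one side of a plane}

Fix a central plane $\Pi$ containing no vertex, viewed as a sphere. Fix also a compact subsurface $Q\subset\Pi$ whose interior contains the punctures.

\begin{definition}
The \emph{reductions} of $\Pi$ are spheres $\Sigma$, each with an upper ball $B^+$ and a lower ball $B^-$, defined inductively. The sphere $\Pi$ is one. Given a reduction, take a disc properly embedded in $B^+$ or $B^-$ and disjoint from $K\cup Q$. If it cuts off a ball containing no heavy arc, move that ball to the other side. The resulting sphere is a reduction.

An arc of $\Pi$ is \emph{unmoved} if it lay in none of the moved balls. A \emph{strand} is a component of $K\cap B^\pm$. It is \emph{heavy} if it contains a heavy arc.
\end{definition}

Heavy arcs are unmoved. So firm punctures remain on $\Sigma$, anchors are strands, and every strand has $O(\log^2n)$ edges. We state results for $B^+$; they hold equally for $B^-$.

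Consider a path $\gamma$ in $B^+$, with ends on $\Sigma$, that is a concatenation of arcs of $\Pi$ and paths in $Q$. Let $[\gamma]$ be the signed sum of the unmoved upper arcs along which it runs.

\begin{lemma}\label{Lem:Invariant}
Let $\beta$ be an anchor. Among such paths $\gamma$ that miss $\beta$ and whose unmoved arcs miss $B_\beta$, the number $[\gamma]\cdot\beta$ depends only on the homotopy class of $\gamma$ in $(B^+\setminus\beta,\Sigma\setminus\beta)$. It is zero if $\gamma$ is homotopic into $\Sigma\setminus\beta$.
\end{lemma}

\begin{proof}
Homotopy classes of paths in $(H\setminus\beta,\Pi\setminus\beta)$ are double cosets of $\pi_1(\Pi\setminus\beta)$. By Definition~\ref{Def:Anchor}(3), two homotopic paths that miss $B_\beta$ are homotopic in the complement of $B_\beta$. So they have the same intersection number with the triangles.

Each move in a reduction is an isotopy of the sphere supported away from $\beta$, so it identifies the sets of homotopy classes. We claim that $\gamma$ corresponds to a path made of its unmoved upper arcs and of paths in $\Pi$. Argue by induction on the number of moves. If the last move took a ball out of $B^+$, then $\gamma$ was already such a path before the move. If it brought a ball into $B^+$, retract that ball onto the disc along which it is attached. This replaces the parts of $\gamma$ in the ball by paths in the previous sphere, and the induction applies to the other parts.
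\end{proof}

An annulus properly embedded in a ball cuts it into two pieces. The \emph{tube} is a ball that meets the boundary sphere in two \emph{end discs}. The \emph{shell} is the exterior of a possibly trivial knot, and meets the sphere in a meridional annulus. A strand in the tube \emph{traverses} it if it joins the two end discs.

\begin{lemma}\label{Lem:Small}
Let $\Sigma$ be a reduction of $\Pi$.
\begin{enumerate}
\item Every disc properly embedded in $B^+\setminus K$ cuts off a ball containing no heavy strand.
\item For every annulus properly embedded in $B^+\setminus K$, either the shell contains no heavy strand, or every heavy strand in the tube traverses it and is the only strand to do so.
\item Let $S\subset\operatorname{int}B^+$ be a sphere that meets $K$ and consists of a component of $Q$ and discs disjoint from $K$. Let $U\subset B^+$ be the ball it bounds, and let $\gamma_0\subset K$ run from $S$ to $\Sigma$ with interior disjoint from both. Then $U$ contains no heavy arc. Moreover, (2) holds in the ball $B^*$ obtained from $B^+$ by removing $U$ and a thin neighbourhood of $\gamma_0$.
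\end{enumerate}
\end{lemma}

\begin{proof}
Whenever we apply Proposition~\ref{Prop:Anchor}, $Y$ contains the edges of the boundedly many strands involved. We use Lemma~\ref{Lem:Invariant} throughout.

(1) Suppose there are heavy strands $A$ and $A'$ on opposite sides of the disc. A strand is homotopic into $\Sigma$ in the complement of any anchor on the other side. Choose $\beta$ with $[A]\cdot\beta\ne0$; it lies on the side of $A$. Choose $\beta'$ with $\beta\cdot\beta'\ne0$ and $[A']\cdot\beta'\ne0$. Then $\beta'$ lies on both sides, a contradiction.

(2) Let $O$ be the shell, and choose $j$ so that $O$ is not homeomorphic to the exterior of $k_j$. We first show that if an anchor $\beta$ of type $j$ lies in the tube, then every strand in $O$ is homotopic into $\Sigma$ in $B^+\setminus\beta$.

If $\beta$ does not traverse the tube, it misses one end disc. The meridian of $O$ then dies in $B^+\setminus\beta$, and so does all of $\pi_1(O)$. If $\beta$ traverses the tube, its closure has winding number one in the solid torus $S^3\setminus O$. Since $k_j$ is hyperbolic and $O$ is not its exterior, $O$ is a solid torus. Its fundamental group is then generated by a curve on $\Sigma$. The assertion follows in both cases.

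Now suppose (2) fails. Then $O$ contains a heavy strand $A$. The tube contains either a heavy strand $A_1$ that does not traverse it, or two traversing strands $A_1,A_2$ with $A_1$ heavy. Put $\Gamma=[A_1]$ in the first case. In the second, orient both strands from the same end disc and put $\Gamma=[A_1]-[A_2]$. As the tube is a ball, $\Gamma\cdot\beta'=0$ for every anchor $\beta'\subset O$ such that $B_{\beta'}$ misses $\Gamma$.

Choose $\beta$ of type $j$ with $[A]\cdot\beta\ne0$. It lies in $O$. Choose $\beta'$ of type $j$ with $\beta\cdot\beta'\ne0$ and $\Gamma\cdot\beta'\ne0$. The first inequality puts $\beta'$ in $O$, which contradicts the second.

(3) Include the edges of $\gamma_0$ in $Y$. The anchors obtained miss $\gamma_0$ and $S$, so they lie in $B^*$. Any subarc of $K$ with an end on $S$ can be extended from that end to $\Sigma$, through $Q$ and along $\gamma_0$.

A component of $K\cap U$, extended at both ends, is homotopic into $\Sigma$ in the complement of these anchors, and the two copies of $\gamma_0$ cancel. By Proposition~\ref{Prop:Anchor}, it contains no heavy arc.

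For a strand $A$ of $B^*$, define $[A]$ using its extension. This adds $0$ or $\pm[\gamma_0]$, and does not change the coefficient of any arc contained in a strand of $B^*$. The proof of (2) now applies unchanged.
\end{proof}

In (2), the \emph{small side} of the annulus is the shell if the shell contains no heavy strand, and the tube otherwise. Thus a small side meets the sphere either in an annulus containing no end of a heavy strand, or in two discs each containing at most one.

\subsection{Spheres that meet a companion torus}

Let $W$ be a companion exterior. Domination of a reduction is defined as for a plane. Suppose that a reduction $\Sigma$ meets $T$ in a nonempty family of meridians. Then $T\cap B^\pm$ consists of annuli. The components of $\Sigma\setminus T$, called \emph{regions}, are the vertices of a tree. Given three firm punctures, their \emph{median region} is the median in this tree of the regions containing them.

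\begin{lemma}\label{Lem:Median}
There is a component $X^+$ of $B^+\setminus T$ that is adjacent to every median region and lies in no small side. Every other component lies in a small side. The same holds for a component $X^-$ of $B^-\setminus T$. Each of $X^\pm$ lies in $W$ if and only if $W$ dominates $\Sigma$.
\end{lemma}

\begin{proof}
If a median region lay in a small side, it would lie in a disc with at most one firm puncture or in an annulus with none. In either case two of the three punctures would lie in one of its complementary discs, which is impossible. So the component $X^+$ adjacent to it lies in no small side. Any other component is separated from $X^+$ by an annulus, and lies in the small side of that annulus. This characterises $X^+$ independently of the punctures. Finally, $W$ dominates $\Sigma$ exactly when some median region lies in $W$.
\end{proof}

We obtain such spheres by \emph{surgery along $T$}. Take finitely many regular planes that are disjoint in $C$, and alter them outside $C$ to become disjoint spheres. Let $Q$ be the complement in them of thin collars of the intersection curves that are inessential on $T$. Compress successively along innermost discs of $T$. The result is a family of disjoint spheres meeting $T$ only in meridians. Each is a component of $Q$ capped by discs that miss $T\cup K$.

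By Lemma~\ref{Lem:Small}(1), one of the spheres coming from each plane $\Pi$ is a reduction of $\Pi$. We call it the \emph{main sphere}. It contains all the firm punctures, and $W$ dominates it if and only if $W$ dominates $\Pi$.

Each component of $W\cap\Pi$ is capped off to a planar surface with the same image in $\pi_1(W)$. The boundary of this surface consists of meridians, and their number is even, as a meridian generates $H_1(W)\cong\Z$. Call the surface \emph{wide} if it has at least four boundary curves. A surface that is not cyclic is wide.

\begin{lemma}\label{Lem:Loose}
Let $\Sigma$ be the main sphere of $\Pi$, and let $S$ be any of the spheres coming from $\Pi$. Let $W'$ be a companion exterior that does not dominate $\Sigma$ and whose boundary meets $\Sigma\cup S$ only in meridians. If $P$ is a wide component of $W'\cap S$, then some disc of $S\setminus P$ contains only loose punctures.
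\end{lemma}

An innermost disc within that disc is a meridian disc of $S^3\setminus W'$. So it contains at least one loose puncture.

\begin{proof}
First let $S=\Sigma$. By Lemma~\ref{Lem:Median}, $P$ lies in a small side in $B^+$. Thus $P$ lies in an annulus containing no end of a heavy upper strand, or in a disc containing at most one. In both cases, at most two discs of $\Sigma\setminus P$ contain ends of heavy upper strands. Likewise, at most two contain ends of heavy lower strands. A disc with a firm puncture is counted both times. So at most three discs are counted, and there are at least four.

Now let $S\ne\Sigma$, say $S\subset B^+$. The lower arcs at the punctures of $S$ have been moved, so they are light. Form $B^*$ as in Lemma~\ref{Lem:Small}(3). Its boundary is $\Sigma$ tubed to $S$ along $K$, so it contains $P$, and its median regions still lie outside $W'$. The proof of Lemma~\ref{Lem:Median} applies in $B^*$. As before, at most two discs of $\partial B^*\setminus P$ contain ends of heavy strands of $B^*$, and one of these contains the tube and the rest of $\Sigma$. Any other disc lies in $S$. The upper arcs at its punctures are light, because $U$ contains no heavy arc.
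\end{proof}

\begin{lemma}\label{Lem:Dominate}
Suppose $W$ dominates a regular plane $\Pi'$. Then:
\begin{enumerate}
\item no companion exterior disjoint from $W$ dominates $\Pi'$;
\item $V$ has a meridian disc that meets $K$ exactly once;
\item $W$ dominates every regular plane.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{Lem:Median}, any three firm punctures lie in three different complementary discs of some component of $W\cap\Pi'$. Two disjoint connected surfaces cannot both have this property for the same three points.

(2) Pass to the main sphere. Since $X^\pm\subset W$, every heavy strand lies in a small tube. So each firm puncture $p$ lies in an end disc of an upper small tube and in an end disc of a lower one. These discs have disjoint or equal boundaries and miss the other firm punctures, so they are nested. All punctures other than $p$ in the smaller disc are loose.

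The smaller discs for different $p$ are disjoint. There are at least $n/\log^2n-1$ of them, and at most $n^{9\eps}$ loose punctures. So one of them contains only $p$. An innermost disc inside it is the required meridian disc.

(3) Any two regular planes are joined by a chain of regular planes in which neighbours are nearly parallel and disjoint in $C$. So we may assume that $\Pi$ and $\Pi'$ are neighbours, oriented so that $\Pi'$ is above $\Pi$. Suppose $W$ does not dominate $\Pi$. Surger both planes along $T$, with main spheres $\Sigma$ and $\Sigma'$.

Choose three edges, far apart along $K$, that cross both planes in firm punctures. They lie on distinct heavy upper strands $A_1,A_2,A_3$ of $\Sigma$, and they show that the upper ball of $\Sigma'$ lies in the upper ball $B^+$ of $\Sigma$. Let $X\subset W$ be the component $X^+$ for $\Sigma'$. By Lemma~\ref{Lem:Median}, $X$ lies in a small side $\Omega$ for $\Sigma$. If $T$ misses $\Sigma$, take $\Omega=W$ instead. In either case $H_1(\Omega)$ is cyclic and $\Omega$ misses two of the three strands, say $A_1$ and $A_2$.

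The upper strand of $\Sigma'$ on the $i$-th chosen edge lies in a small tube adjacent to $X$, and is the only strand traversing it. So $X$ contains a curve homologous in $B^+\setminus K$ to a meridian of $A_i$. Thus $H_1(\Omega)$ surjects onto $H_1(B^+\setminus(A_1\cup A_2))\cong\Z^2$, a contradiction.
\end{proof}

\subsection{The rotating plane}

\begin{proof}[Proof of Theorem~\ref{Thm:Dominate}]
Suppose the theorem fails for $W$. By Lemma~\ref{Lem:Dominate}(3), $W$ dominates no regular plane. By Proposition~\ref{Prop:Path} and Lemma~\ref{Lem:Rotate}, there is a clean regular plane $\Pi$, with $|t|<1/2$, such that a component of $W\cap\Pi$ is not cyclic.

For each edge $e$ that is flat for $\Pi$, choose planes $\Pi_e^+$ above $\Pi$ and $\Pi_e^-$ below it, parallel to $\Pi$ and at distance between $3h(e)$ and $4h(e)$. Choose them all regular and distinct. Surger these planes and $\Pi$ simultaneously along $T$. Let $\Sigma_e^\pm$ be the main sphere of $\Pi_e^\pm$. The noncyclic component is capped off to a wide surface $P$ on some sphere $S$ coming from $\Pi$.

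Every annulus component of $W\cap\Sigma_e^\pm$ is boundary parallel in $W$. The regions of parallelism are cyclic. So they miss $P$, and any two are nested or disjoint. Remove slight enlargements of the maximal ones from $W$, to get a companion exterior $W'$ containing $P$. Write $T'$ for its boundary and $V'$ for the complementary solid torus. Each component of the intersection of $W'$ with one of our spheres is also a component for $W$. So $W'$ dominates no main sphere, and all components of $W'\cap\Sigma_e^\pm$ are wide.

By Lemma~\ref{Lem:Loose}, there is a meridian disc $D\subset S$ of $V'$ whose punctures are all loose. Let $e$ be an edge that meets $D$. It is flat for $\Pi$ by Lemma~\ref{Lem:Heavy}. From now on we drop the subscript $e$ from $\Pi_e^\pm$ and $\Sigma_e^\pm$.

Let $I\subset K$ consist of the edges within $n^{1/100}$ steps of $e$. By (C1), (C2) and the choice of $\Pi^\pm$, the edge $e$ is the only edge of $I$ that is flat for $\Pi$, and no edge of $I$ is flat for $\Pi^\pm$. In particular, $I$ meets $D$ exactly once.

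\textbf{Step 1: $W'$ misses $\Sigma^+$ and $\Sigma^-$.} Suppose $W'$ meets $\Sigma^+$. Lemma~\ref{Lem:Loose} gives a meridian disc $D'\subset\Sigma^+$ of $V'$ whose punctures are all loose for $\Pi^+$. So $D'$ misses $I$.

We claim that every curve of $T'\cap\Sigma^+$ bounds a disc in $\Sigma^+$ containing at most one firm puncture. This holds for $\partial D'$. It holds for both boundary curves of an annulus whose small side is a tube. The two boundary curves of an annulus whose small side is a shell divide the firm punctures in the same way. Since $T'$ is a cyclic union of such annuli, the claim follows.

Let $R$ be a median region of $\Sigma^+$. It lies in $V'$, and by the claim each of its complementary discs contains at most one firm puncture. The region just inside such a disc is a wide component of $W'\cap\Sigma^+$. The disc given by Lemma~\ref{Lem:Loose} for this component contains no firm puncture, so it is not the one containing $R$. Hence each complementary disc of $R$ contains a loose puncture. It follows that at most $n^{9\eps}$ firm punctures lie outside $R$.

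On each side of $e$, the path $I$ has at least $n^{1/100}/\log^2n-1$ firm punctures of $\Pi^+$. So there is one in $R$ on each side. The part of $I$ between them, closed by a path in $R$, is a loop in $V'$. It meets $D$ exactly once and misses $D'$. This is impossible, as both are meridian discs. The same argument applies to $\Sigma^-$.

\textbf{Step 2: An unknot of winding number one.} Write $e=uv$ with $v$ above $\Pi$, and let $y,u,v,x$ be consecutive vertices. By (C1) and Lemma~\ref{Lem:Heavy}, the arcs containing $x$ and $y$ are heavy for each of $\Pi$, $\Pi^+$ and $\Pi^-$. The puncture of $\Pi$ on $e$ is loose, so $x$ is below $\Pi$ and $y$ is above it. By (C1), $x$ is below $\Pi^-$ and $y$ is above $\Pi^+$.

Let $\zeta$ be the part of the path $yuvx$ in the slab between $\Pi^-$ and $\Pi^+$. It consists of three segments, and its ends are firm punctures of $\Pi^+$ and $\Pi^-$. By (C1), it lies within $O(n^{-\eps})$ of $e$.

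By Lemma~\ref{Lem:Typical}(4), some other edge crosses the slab almost perpendicularly, in firm punctures, in a segment $\zeta'$ that is separated from $\zeta$ by a plane perpendicular to $\Pi$. This edge is not flat for $\Pi$, so it misses $D$. Join the ends of $\zeta$ and $\zeta'$ by simple paths in the components of $Q$ that lie on $\Sigma^+$ and $\Sigma^-$. By Step 1, we get a knot $L\subset V'$. It meets $D$ exactly once. Since the core of $V'$ is knotted, $L$ is nontrivial.

On the other hand, the joining paths lie in $\Pi^\pm$, and the knot type of $L$ does not depend on which simple paths in these spheres are used. We can also slide $\zeta'$ far away from $\zeta$ within the slab. So $L$ is isotopic to the closure at infinity of the polygonal line made of $e$ and the rays from $u$ through $y$ and from $v$ through $x$. This closure is isotopic to a quadrilateral, so it is trivial. This contradiction proves the theorem.
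\end{proof}

\section{Hyperbolicity of confined random polygons}\label{Sec:Main}

\begin{theorem}\label{Thm:Main}
Let $\mu$ be a probability measure on a convex body $C\subset\R^3$ whose density lies between two positive constants. Let $K_n$ be the closed polygon through $n$ independent points with law $\mu$. With probability $1-O(n^{-\eps})$, where $\eps=10^{-4}$, both of the following hold:
\begin{enumerate}
\item The complement of $K_n$ admits a complete hyperbolic structure of finite volume. In particular, $K_n$ is nontrivial, prime and not a satellite.
\item The exterior of $K_n$ contains an essential planar surface whose boundary consists of at least $n/(2\log^2n)$ meridians.
\end{enumerate}
\end{theorem}

\begin{proof}
The assumptions of Section~\ref{Sec:Tori} hold with the stated probability. We begin with (2). Take a central plane containing no vertex, with $Q$ a union of small discs about the punctures. If a reduction is compressible in the exterior of $K$, then Lemma~\ref{Lem:Small}(1) gives a reduction with fewer punctures. So some reduction is incompressible, and it retains all the firm punctures. In an irreducible manifold with torus boundary, a connected two-sided incompressible surface with boundary is essential unless it is an annulus \cite[Section 1.2]{Hat}. This proves (2).

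The exteriors of the unknot and of torus knots are Seifert fibred over a disc. A two-sided essential surface in such a manifold is isotopic to a vertical or a horizontal one \cite[Section 1.2]{Hat}. A vertical surface is an annulus or a torus, and a horizontal one is nonseparating. The surface in (2) is separating and has more than two boundary curves. So $K$ is neither trivial nor a torus knot.

The closure of $S^3\setminus C$ is a ball disjoint from $K$, so knot exteriors in $S^3\setminus K$ can be isotoped into $\operatorname{int}C$. If $K$ were composite, two of its prime summands would give disjoint companion exteriors. By Theorem~\ref{Thm:Dominate}, both would dominate a generic central plane, contrary to Lemma~\ref{Lem:Dominate}(1). So $K$ is prime.

Suppose $T_0$ is an essential torus in $S^3\setminus K$. On the side away from $K$, it bounds the exterior $W_0$ of a nontrivial knot. A prime summand of that knot gives a companion exterior $W\subset\operatorname{int}W_0$. By Theorem~\ref{Thm:Dominate} and Lemma~\ref{Lem:Dominate}(2), the complementary solid torus $V$ has a meridian disc meeting $K$ once. Thus the core of $V$ is a summand of $K$. As $K$ is prime, $K$ is itself a core of $V$. Then $T_0$ is an incompressible torus in the product $V\setminus K$, so it is boundary parallel, a contradiction.

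Thus $K$ is not trivial, a torus knot or a satellite. By Thurston's theorem \cite{Thu}, it is hyperbolic.
\end{proof}

\section{Further discussion}

We have not tried to optimise $\eps$, but the failure probability in Theorem~\ref{Thm:Main} does decay only polynomially. With probability at least $n^{-O(1)}$, a bounded number of consecutive vertices tie a trefoil inside a ball of radius $1/n$ that the rest of the polygon avoids. The knot then has a trefoil summand and is not hyperbolic. What is the correct exponent, and are such small summands the most likely cause of failure?

Our estimates use the independence of the vertices and both bounds on the density. They do not cover Gaussian vertices, vertices on a sphere, or equilateral polygons in a fixed container. The topological argument in Section~\ref{Sec:Tori} uses no randomness, so it is natural to ask whether analogues of Propositions~\ref{Prop:Path} and~\ref{Prop:Anchor} hold in those models.

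\begin{thebibliography}{99}

\bibitem{Ars} J.~Arsuaga, T.~Blackstone, Y.~Diao, K.~Hinson, E.~Karadayi and M.~Saito, \emph{Sampling large random knots in a confined space}, J. Phys. A \textbf{40} (2007), 11697--11711.

\bibitem{Del} M.~Delbr\"uck, \emph{Knotting problems in biology}, Proc. Sympos. Appl. Math. \textbf{14} (1962), 55--63.

\bibitem{DPS} Y.~Diao, N.~Pippenger and D.~W. Sumners, \emph{On random knots}, J. Knot Theory Ramifications \textbf{3} (1994), 419--429.

\bibitem{EZ} C.~Even-Zohar, \emph{Models of random knots}, J. Appl. Comput. Topol. \textbf{1} (2017), 263--296.

\bibitem{EHLN} C.~Even-Zohar, J.~Hass, N.~Linial and T.~Nowik, \emph{The distribution of knots in the Petaluma model}, Algebr. Geom. Topol. \textbf{18} (2018), 3647--3667.

\bibitem{FW} H.~L. Frisch and E.~Wasserman, \emph{Chemical topology}, J. Amer. Chem. Soc. \textbf{83} (1961), 3789--3795.

\bibitem{Hat} A.~Hatcher, \emph{Notes on basic $3$-manifold topology}, lecture notes.

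\bibitem{Hui} C.~O.~Y. Hui, \emph{A geometric classification of rod complements in the $3$-torus}, arXiv:2307.06317.

\bibitem{IM} K.~Ichihara and J.~Ma, \emph{A random link via bridge position is hyperbolic}, Topology Appl. \textbf{230} (2017), 131--138.

\bibitem{KR} A.~Kolpakov and I.~Rivin, \emph{Random knots via Stiefel manifolds}, arXiv:2608.07605.

\bibitem{Ma} J.~Ma, \emph{The closure of a random braid is a hyperbolic link}, Proc. Amer. Math. Soc. \textbf{142} (2014), 695--701.

\bibitem{Mil} K.~C. Millett, \emph{Monte Carlo explorations of polygonal knot spaces}, Knots in Hellas '98, World Scientific, 2000, 306--334.

\bibitem{Pip} N.~Pippenger, \emph{Knots in random walks}, Discrete Appl. Math. \textbf{25} (1989), 273--278.

\bibitem{Sch} H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61} (1954), 245--288.

\bibitem{Schu} J.~Schultens, \emph{Additivity of bridge numbers of knots}, Math. Proc. Cambridge Philos. Soc. \textbf{135} (2003), 539--544.

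\bibitem{SW} D.~W. Sumners and S.~G. Whittington, \emph{Knots in self-avoiding walks}, J. Phys. A \textbf{21} (1988), 1689--1694.

\bibitem{Thu} W.~P. Thurston, \emph{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. (N.S.) \textbf{6} (1982), 357--381.

\end{thebibliography}

\end{document}
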